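\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\Cb}{\mathbf{C}}
\newcommand{\Ub}{\mathbf{U}}
\newcommand{\Ab}{\mathbf{A}}
\newcommand{\Nb}{\mathbf{N}}
\newcommand{\Jb}{\mathbf{J}}
\newcommand{\Gb}{\mathbf{G}}
\newcommand{\Lb}{\mathbf{L}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fu}{\mathfrak{u}}
\DeclareMathOperator{\Eis}{Eis}
\DeclareMathOperator{\eu}{eu}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\im}{im}
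\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\no}[1]{\par\bigskip\noindent\textbf{#1.}\ }

\newtheorem{theore}{Theorem}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\numberwithin{equation}{section}
\title{Commuting varieties and Langlands duality for a fixed curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Schiffmann and Vasserot identified a subquotient of the equivariant $K$-theory of the genus $g$ commuting variety of a reductive group with a universal space of spherical Eisenstein series. We treat the whole $K$-group and an individual curve $X$ over $\mathbb{F}_q$. The specialization of the $K$-group at the Weil numbers of $X$ is the direct sum of the space of spherical Eisenstein series of $X$ and of a torsion module. The torsion vanishes, so that the correspondence is an isomorphism, unless the group has a factor of type $E_7$ or $E_8$ and $\sqrt{-q}$ is a Weil number of $X$. In that case it never vanishes.
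\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\no{0.1} Fix a smooth projective geometrically connected curve $X$ of genus $g\geq 1$ over $\mathbb{F}_q$, with Weil numbers $\alpha_1,\bar\alpha_1,\dots,\alpha_g,\bar\alpha_g$. Let $G$ be a connected complex reductive group, with Lie algebra $\fg$, maximal torus $H$, Weyl group $W$ and a choice of positive roots. Let $\check G\supset\check H$ be the split dual groups over $\mathbb{F}_q$. All representation rings $R(\cdot)$ and all $K$-groups have complex coefficients.

The connected components of $Bun_{\check H}X$ are indexed by the characters of $H$. Inducing their characteristic functions gives a linear map $\Eis$ from $R(H)$ to the space of finitely supported functions on the set $Bun_{\check G}X$. We normalize it as in \cite[\S B.2]{SV}, with the twist by the canonical bundle used there. Its image $\Ub_X$ is the space of \emph{spherical Eisenstein series}. It is a module over the Hecke algebra $R(G)$. For $G=GL_r$ it is the rank $r$ part of the spherical Hall algebra of $X$.

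On the dual side, the neighborhood of the trivial local system is modelled on the commuting variety
$$C=\Big\{(a,b)\in\fg^g\times\fg^g\;;\;\sum_i[a_i,b_i]=0\Big\}.$$
Let $T$ be the torus with coordinates $p,x_1,\dots,x_g$, and put $y_i=p/x_i$ and $R=R(T)$. We let $T$ scale $a_i$ by $x_i$ and $b_i$ by $y_i$. Set $\Cb=K^{G\times T}(C)$. There are maps
$$R(H\times T)\xrightarrow{\ \mu\ }\Cb\xrightarrow{\ \gamma\ }R(G\times T),$$
where $\mu$ is the Hall induction and $\gamma$ is the direct image to $\fg^{2g}$ followed by the restriction to the origin. The curve defines a point $t_X\in T$, namely $p=q^{-1}$, $x_i=\alpha_i^{-1}$. A subscript $X$ denotes the fiber at this point, so that $\Cb_X=\Cb\otimes_R\CC_{t_X}$.

\no{0.2} The two sides are related by the operator
$$\Psi(F)=\sum_{w\in W}w\Big(F\prod_{\beta>0}k(e^\beta)\Big),\qquad
k(z)=\frac{1-p^{-1}z^{-1}}{1-z}\prod_{i=1}^g(1-x_i^{-1}z)(1-y_i^{-1}z).$$
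Indeed, Schiffmann and Vasserot prove in \cite[\S\S B.2--B.3]{SV} that
\begin{equation}\label{E:SV}
\gamma\circ\mu=\Psi,\qquad \ker(\Eis)=\ker(\Psi_X).
\end{equation}
The second equality comes from the Gindikin--Karpelevich formula, and it is the only automorphic fact that we use. They define the universal space $\Ub_R$ to be the image of $\Psi$. It comes with a surjection $\Ub_R\otimes_R\CC_{t_X}\to\Ub_X$. Their main theorem \cite[Thm.~3.1 and \S B.4]{SV} is an isomorphism
$$\im(\mu)/\text{torsion}\;\simeq\;\Ub_R.$$
It leaves three questions open: whether there is any torsion, whether $\im(\mu)$ is all of $\Cb$, and what happens for a given curve. They conjecture that there is no torsion, and they raise the last question in \cite[\S 0.3]{SV}.

For $GL_r$ these questions are now well understood. Over the fraction field of $R$, Varagnolo and Vasserot \cite{VV} proved that $\gamma$ is injective. Negu\c t \cite{N} proved that $\mu$ is surjective over this field, using the wheel conditions of Zhao \cite{Z}, and he also determined the image of $\Psi_X$ for every curve. This led to the presentation of the spherical Hall algebra in \cite{NSS}. Jindal and Negu\c t \cite{JN} described an integral form of the $K$-theoretic Hall algebra by divisibility conditions. All these works concern quivers. For other groups, Gubarevich \cite{Gu} studied the homological analogue of $\gamma$ and showed that the image of $\gamma$ satisfies wheel conditions.

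\no{0.3} Our results hold for all reductive groups and all curves.

\begin{theore}\label{T:1}
There is a unique $R(G)$-linear map $\Theta_X:\Cb_X\to\Ub_X$ such that $\Theta_X\circ\mu_X=\Eis$. Its kernel is the $R(G)$-torsion submodule $\Cb_X^{tors}$, and its restriction to $\im(\mu_X)$ is bijective. Thus
$$\Cb_X\simeq\Ub_X\oplus\Cb_X^{tors}.$$
\end{theore}

One might expect $\Theta_X$ to be an isomorphism in all cases. This is false, and we determine exactly when it fails.

\begin{theore}\label{T:2}
The following are equivalent.
\begin{enumerate}
\item[$(a)$] The map $\Theta_X:\Cb_X\to\Ub_X$ is an isomorphism.
\item[$(b)$] The $R(G)$-module $\Cb_X$ is torsion free.
\item[$(c)$] The Hall induction $\mu_X$ is surjective.
\item[$(d)$] The map $\Ub_R\otimes_R\CC_{t_X}\to\Ub_X$ is an isomorphism.
\item[$(e)$] The Lie algebra $\fg$ has no simple factor of type $E_7$ or $E_8$, or $\sqrt{-q}$ is not a Weil number of $X$.
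\end{enumerate}
If $\sqrt{-q}$ is a Weil number of $X$ and $G$ is simple, then $\Cb_X^{tors}$ is a line in type $E_7$, and its support in $H/W$ is one-dimensional in type $E_8$.
\end{theore}

For instance, $\sqrt{-q}$ is a Weil number of any elliptic curve with $q+1$ rational points. We also remove the torsion quotient and the restriction to $\im(\mu)$ from the universal statement. Put $\delta=\prod_d(1-p^d)$, where $d$ runs over the degrees of the fundamental invariants of $\fg$.

\begin{theore}\label{T:3}
The module $\Cb[\delta^{-1}]$ is torsion free over $R(G\times T)$, and $\gamma$ identifies it with the explicit ideal \eqref{E:J} below. The map $\gamma$ induces an isomorphism $\Cb\otimes_R\mathcal O\simeq\Ub_R\otimes_R\mathcal O$ when $\mathcal O$ is the fraction field of $R$. The same holds when $\mathcal O$ is the local ring of $T$ at $t_X$, provided that condition $(e)$ is satisfied.
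\end{theore}

\no{0.4} We first filter $\Cb$ by nilpotent orbits, following the method used for quivers in \cite{VV} and \cite{JN}. This embeds $\Cb_X$ into the ring of functions on the variety of pairs $(s,f)$ with $s$ semisimple and $\Ad(s)f=q^{-1}f$, taken up to conjugacy. We then compute the Hall induction near each pair. The reduction to tempered pairs uses a parabolic subgroup borrowed from Kazhdan and Lusztig \cite{KL}, see also \cite{Lu}. In the end only three cases remain, one in $E_7$ and two in $E_8$, and we treat them by hand.

Tempered pairs and integrals over Springer fibers also appear in the description of the $L^2$-closure of $\Ub_X$ by Kazhdan and Okounkov \cite{KO}; see \cite{DHO} for number fields. Gaitsgory, Lafforgue and Raskin \cite{GLR} use the geometric Langlands equivalence to filter the space of all unramified automorphic functions by nilpotent orbits, and their graded pieces are parallel to ours. We do not use these results.

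\no{0.5} Two things are not proved here. First, the conjecture that $\Cb$ is torsion free \cite[\S B.3]{SV} is established only away from the finitely many roots of unity $p$ where $\delta$ vanishes. No curve gives such a value of $p$. Second, we do not realize $\Cb_X^{tors}$ by automorphic functions. We expect it to correspond to a cusp form on $E_7$ and to the Eisenstein series induced from that form.

\no{0.6} Section 1 computes $\Cb$. Section 2 studies the Hall induction near a semisimple element. Section 3 deals with the three special cases, and Section 4 proves the theorems. A parity check on nilpotent orbits is left to the appendix.

\section{$K$-theory of the commuting variety}

\no{1.1} Put $\Gb=G\times T$ and $S=R(\Gb)$. For a representation $M$ we write $\Lambda(M)=\sum_i(-1)^i\Lambda^iM^*$. We use the localization sequence and the homotopy invariance of the equivariant $K$-theory of coherent sheaves \cite{Th}. The objects attached to a Levi subgroup $L$ carry a subscript $L$. The following lemma is the construction of \cite[\S\S 2.3--2.5]{SV}.

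\begin{lem}\label{L:hall}
Let $P=LU$ be a parabolic subgroup with $H\subset L$. If $F\in\im(\gamma_L)$ then
$\sum_{w\in W/W_L}w\big(F\prod_{\beta}k(e^\beta)\big)\in\im(\gamma)$,
where $\beta$ runs over the roots of $\fu$.
\end{lem}

\begin{proof}
Write $F=\gamma_L(\xi)$ and pull $\xi$ back to the preimage of $C_L$ in $\fp^{2g}$. On this preimage $\sum[a_i,b_i]$ is a section of $p\fu$. Tensoring with its Koszul complex gives a class supported on $C\cap\fp^{2g}$, whose image in $K^{P\times T}(\fp^{2g})$ is $F\Lambda(p\fu)$. Push this class forward along the proper map $G\times_P(C\cap\fp^{2g})\to C$. By the fixed point formula on $G/P$, the image of the result under $\gamma$ is
$$\sum_{w\in W/W_L}w\Big(F\,\frac{\Lambda(p\fu)\prod_i\Lambda(x_i\fg/\fp)\Lambda(y_i\fg/\fp)}{\Lambda(\fg/\fp)}\Big),$$
which is the required sum.
\end{proof}

\no{1.2} Consider the $\Gb$-modules
$$E=p^{-1}\fg,\qquad V=\bigoplus_ix_i\fg,\qquad V'=p^{-1}V=\bigoplus_iy_i^{-1}\fg.$$
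The bracket is an equivariant map $E\times V\to V'$. Let $I\subset E\times V$ be its zero set. Define $\gamma_I:K^\Gb(I)\to K^\Gb(E\times V)=S$ by direct image. The next lemma is an elementary form of dimensional reduction, compare \cite[\S 2.1]{VV}.

\begin{lem}\label{L:dimred}
The maps $\gamma$ and $\gamma_I$ have the same image and isomorphic kernels.
\end{lem}

\begin{proof}
A nondegenerate invariant form on $\fg$ identifies the space of pairs $(a,b)$ with $V\times(V')^*$. Let $Q\subset E\times V\times(V')^*$ be the $\Gb$-stable hypersurface defined by
$$\Big(f,\sum_i[a_i,b_i]\Big)=\sum_i([f,a_i],b_i)=1.$$
It is a torsor under an equivariant vector bundle over the complement of $C$, and also over the complement of $I$. Hence both localization sequences have the form
$$K_1^\Gb(pt)\to K_1^\Gb(Q)\to\;\bullet\;\to S\to K^\Gb(Q),$$
where the two outer maps are the pull-backs along $Q\to pt$.
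\end{proof}

\no{1.3} Let $f\in E$ be nilpotent. Choose a Jacobson--Morozov homomorphism $\phi:SL_2\to G$ whose diagonal cocharacter $h$ satisfies $\Ad h(v)f=v^{-2}f$. We write $M(j)$ for the $h$-weight spaces of a module $M$, and $Z_\phi$ for the centralizer of $\phi$ in $G$. The stabilizer $\Gb_f$ of $f$ has the Levi factor
\begin{equation}\label{E:levi}
\{(h(v)z,t)\;;\;z\in Z_\phi,\ t\in T,\ v^2p(t)=1\}.
\end{equation}
The ring $S_f=R(\Gb_f)$ is the ring of class functions on \eqref{E:levi}. It is reduced, and it is finite over $S$ by \cite{Se}. It is flat over $R$, being a direct summand of $R(Z_\phi)\otimes R[p^{1/2}]$. We denote the restriction $S\to S_f$ by $F\mapsto F|_f$. Let $V^f\subset V$ be the kernel of $\ad f$, and put
$$n_f=\Lambda(E/[\fg,f]),\qquad \ell_f=\Lambda(V/V^f).$$

The eigenvalues of $(h(v)z,t)$ on $E/[\fg,f]$ have the form $v^{j+2}\zeta$, where $j\geq0$ and $\zeta$ is an eigenvalue of $\Ad z$. Each component of $Z_\phi$ contains an element of finite order. Therefore $n_f$ is not a zero divisor in $S_f$, nor in $S_f\otimes_R\CC_t$ if $|p(t)|\neq1$.

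Next, $S_f$ is a ring of Laurent polynomials in $x_1,\dots,x_g$, and $n_f$ lies in its ring of coefficients. The element $\ell_f$ is a polynomial in the $x_i^{-1}$ with constant term $1$. Therefore $\ell_f$ is not a zero divisor in $S_f$, nor in $S_f/(n_f)$.

\no{1.4} \emph{From now on we invert $\delta$ in $R$ and in all $R$-modules.} Consider the ideal
\begin{equation}\label{E:J}
\Jb=\{F\in S\;;\;F|_f\in\ell_fS_f\text{ for every nilpotent }f\},
\end{equation}
and set $r_f(F)=F|_f/\ell_f$ for $F\in\Jb$. Number the nilpotent orbits $O_1,\dots,O_N$ by nondecreasing dimension. Let $\Jb_{\leq j}$ consist of the $F\in\Jb$ such that $F|_f=0$ for all $f\in O_{j+1}\cup\dots\cup O_N$.

\begin{prop}\label{P:J}
The map $\gamma$ is an isomorphism $\Cb\to\Jb$. We have $\Jb_{\leq0}=0$, and for $f\in O_j$ the map $r_f$ induces an isomorphism $\Jb_{\leq j}/\Jb_{\leq j-1}\to n_fS_f$.
\end{prop}

\begin{proof}
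By Lemma~\ref{L:dimred} we may work with $\gamma_I$. Let $I_{\leq j}$ be the closed subset of $I$ lying over $O_1\cup\dots\cup O_j$. Over the locus where an invariant polynomial of degree $d$ on $E$ is invertible, that polynomial trivializes the character $p^d$, so $1-p^d$ kills all equivariant $K$-groups. Stratifying $I\setminus I_{\leq N}$ by means of the fundamental invariants, we get $K^\Gb(I)=K^\Gb(I_{\leq N})$.

Fix $f\in O_j$. The part of $I$ over $O_j$ is a vector bundle with fiber $V^f$, so there is an exact sequence
$$K^\Gb(I_{\leq j-1})\to K^\Gb(I_{\leq j})\to S_f\to0.$$
Let $\xi\in K^\Gb(I_{\leq j})$ have image $c\in S_f$. We may compute $\gamma_I(\xi)|_{f'}$ by restricting to the point $(f',0)$ of $E\times V$. The self-intersection formula gives
\begin{equation}\label{E:triang}
\gamma_I(\xi)|_f=n_f\ell_fc,\qquad \gamma_I(\xi)|_{f'}=0\quad\text{for }f'\in O_i,\ i>j.
\end{equation}
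Since $n_f\ell_f$ is not a zero divisor, induction on $j$ shows that $\gamma_I$ is injective. The derived restriction to $\{f\}\times V$ of a class supported on $I$ is supported on $V^f$, so it is a multiple of $\ell_f$. Hence $\im(\gamma_I)\subset\Jb$.

The argument so far also applies when $V$ and $V'$ are replaced by $0$. In that case $I=E$ and $\gamma_I$ is onto. By \eqref{E:triang}, an element $F\in S$ which restricts to zero on all $O_i$ with $i>j$ then comes from $O_1\cup\dots\cup O_j$. So $n_f$ divides $F|_f$, and $F=0$ if $j=0$.

We return to the given $V$. Let $F\in\Jb_{\leq j}$. We have just seen that $n_f$ divides $\ell_fr_f(F)$, hence it divides $r_f(F)$. By \eqref{E:triang}, $F$ is congruent modulo $\Jb_{\leq j-1}$ to an element of $\gamma_I(K^\Gb(I_{\leq j}))$, and every multiple of $n_f$ occurs as some $r_f(F)$. The proposition follows by induction on $j$.
\end{proof}

\no{1.5} For $t\in T$ write $q=p(t)^{-1}$ and $\alpha_i=x_i(t)^{-1}$. We call $t$ \emph{admissible} if
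$$1<|\alpha_i|<|q|\quad\text{for all }i,$$
as in \cite{N}. We call it \emph{resonant} if $\alpha_i^2=-q$ for some $i$. The point $t_X$ is admissible because $|\alpha_i|=q^{1/2}$. It is resonant if and only if $\sqrt{-q}$ is a Weil number of $X$.

Fix an admissible $t$ and a square root $v$ of $q$. The substitution $(a_i,b_i)\mapsto(b_i,-a_i)$ preserves $C$ and exchanges $x_i$ with $y_i$, and $\Psi$ is symmetric under this exchange. So we may and will assume that all the $\alpha_i$ with $\alpha_i^2=-q$ are equal.

A \emph{parameter} is a pair $(s,f)\in G\times\fg$ with $s$ semisimple and $\Ad(s)f=q^{-1}f$. Then $f$ is nilpotent and $(s,t)\in\Gb_f$. We can therefore choose $\phi$ so that
$$s=h(v)z,\qquad z\in Z_\phi.$$
The conjugacy classes of parameters are the points of the reduced variety
$$\Pc=\bigsqcup_f\Spec(S_f\otimes_R\CC_t)=\bigsqcup_f\Spec R(Z_\phi),$$
where $f$ runs over representatives of the nilpotent orbits. It is finite over $H/W$. The maps $r_f$ specialize to an $R(G)$-linear map $r:\Cb_t\to\CC[\Pc]$, where $\Cb_t=\Cb\otimes_R\CC_t$, and
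\begin{equation}\label{E:gammar}
\gamma_t(\xi)(s)=\ell_f(s,t)\cdot r(\xi)(s,f).
\end{equation}

\begin{cor}\label{C:inj}
The $R$-module $\Jb$ is flat, and $r:\Cb_t\to\CC[\Pc]$ is injective.
\end{cor}

\begin{proof}
The subquotients in Proposition~\ref{P:J} are isomorphic to the flat $R$-modules $S_f$. So $\Jb$ is flat and the filtration specializes to a filtration of $\Cb_t$. The map $r$ is triangular for this filtration. Its diagonal entries are the multiplications by the $n_f$, which are injective by \S1.3.
\end{proof}

Let $\fm_t\subset R$ be the ideal of $t$. We will compare the two ideals
$$\Ab=\im(\Psi)\subset\Jb,\qquad\Nb=\Jb\cap\fm_tS.$$
Their images in $\Cb_t$ are $\im(\mu_t)$ and $\ker(\gamma_t)$.

\section{Local Hall induction}

\no{2.1} For a linear algebraic group $\Gamma$ put $\Hc_\Gamma=H^*(B\Gamma,\CC)$, graded by half the cohomological degree. This is the ring of invariant polynomials on the Lie algebra of a Levi factor. We write $\eu$ for equivariant Euler classes. Let $\sigma\in\Gamma$ be semisimple, with centralizer $\Gamma_\sigma$. By Luna's slice theorem, the map $F\mapsto F(\sigma\exp(\cdot))$ identifies the completion of $R(\Gamma)$ at $\sigma$ with the completion of $\Hc_{\Gamma_\sigma}$. It takes $\Lambda(M)$ to a unit times $\eu(M^\sigma)$. The groups need not be connected.

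Fix a semisimple element $s\in G$, with centralizer $G_s$, and put $\sigma=(s,t)$. Write $\fg[c]$ for the $c$-eigenspace of $\Ad s$ and $\fg_s=\fg[1]$. Set
$$\fe=E^\sigma=\fg[q^{-1}],\qquad\fa=V^\sigma=\bigoplus_i\fg[\alpha_i],\qquad\fa'=(V')^\sigma=\bigoplus_i\fg[\alpha_i/q].$$
If $\fp\subset\fg$ is an $s$-stable subspace, then $\fe_\fp$, $\fa_\fp$, $\fa'_\fp$ consist of the vectors whose components lie in $\fp$.

The points of $\Pc$ over $s$ correspond to the $G_s$-orbits in $\fe$, which are finite in number and stable under $T$. Each orbit $G_sf$ is open and closed in $Gf\cap\fe$, so its boundary lies in nilpotent $G$-orbits of smaller dimension. Let $\Gb_{\sigma,f}$ be the stabilizer of $f$ in $\Gb_\sigma=G_s\times T$. Since completion is exact, the completion of $\Jb$ at $\sigma$ is that of the graded ideal
$$\Jb_\sigma=\{F\in\Hc_{\Gb_\sigma}\;;\;F|_f\in\eu(\fa/\fa^f)\,\Hc_{\Gb_{\sigma,f}}\text{ for all }f\in\fe\}.$$
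Put $\rho_f(F)=F|_f/\eu(\fa/\fa^f)$. Up to a unit this is the germ of $r_f(F)$. By Proposition~\ref{P:J}, the ideal $\Jb_\sigma$ has a filtration by graded ideals, and the maps $\rho_f$ identify its $j$th subquotient with
\begin{equation}\label{E:gr}
\bigoplus_{f\in(O_j\cap\fe)/G_s}\eu(\fe/[\fg_s,f])\,\Hc_{\Gb_{\sigma,f}}.
\end{equation}

We say that a graded ideal contained in $\Jb_\sigma$ is \emph{full at} $f$ if, for each $c\in\Hc_{\Gb_{\sigma,f}}$, it contains an element $F$ such that
$$\rho_f(F)=c\,\eu(\fe/[\fg_s,f]),\qquad F|_{f'}=0\quad\text{for }f'\in\fe\setminus\overline{G_sf}.$$
By \eqref{E:gr}, an ideal which is full at every $f\in\fe$ is equal to $\Jb_\sigma$.

\no{2.2} Let $P=LU$ be a parabolic subgroup with $s\in L$, and put $\Lb=L\times T$. Using the proper map $\pi:G_s\times_{P_s}\fe_\fp\to\fe$ we define
$$\ind_P:\Hc_{\Lb_\sigma}\to\Hc_{\Gb_\sigma},\qquad F\mapsto\pi_*\big(F\,\eu(\fa/\fa_\fp)\,\eu(\fa'_\fu)\big).$$
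After a conjugation we may assume that $s\in H\subset L$. Let $W_s$ be the stabilizer of $s$ in $W$. The fixed point formula gives
\begin{equation}\label{E:ind}
\ind_P(F)=\sum_{w\in W_s/(W_s\cap W_L)}w\Big(F\,\frac{\eu(\fe/\fe_\fp)\,\eu(\fa/\fa_\fp)\,\eu(\fa'_\fu)}{\eu(\fg_s/\fp_s)}\Big).
\end{equation}
Let $\Ab_\sigma$ be the sum of the images of $\ind_B$ over all Borel subgroups $B$ containing $s$. Let $\Nb_\sigma$ be the set of elements of $\Jb_\sigma$ which vanish on $\fg_s\times\{0\}\subset\fg_s\times\ft$, where $\ft=\mathrm{Lie}\,T$.

\begin{lem}\label{L:local}
The completions of $\Ab$ and $\Nb$ at $\sigma$ are those of $\Ab_\sigma$ and $\Nb_\sigma$. The map $\ind_P$ sends $\Ab_{L,\sigma}$ into $\Ab_\sigma$ and $\Nb_{L,\sigma}$ into $\Nb_\sigma$.
\end{lem}

\begin{proof}
As $\beta$ runs over the roots of $\fu$, the characters $p^{-1}e^{-\beta}$, $x_ie^{-\beta}$, $y_i^{-1}e^\beta$ and $e^{-\beta}$ run over the weights of $E/E_\fp$, $V/V_\fp$, $V'_\fu$ and $\fg/\fp$. So the germ of $\prod_\beta k(e^\beta)$ at $\sigma$ is a $(W_s\cap W_L)$-invariant unit times the fraction in \eqref{E:ind}. The completion of the $S$-module $R(\Lb)$ at $\sigma$ is the product of its completions at the points above $\sigma$. On the factor at $\sigma$ itself, the operator of Lemma~\ref{L:hall} is therefore $\ind_P$ precomposed with the multiplication by a unit. The other factors give the same maps for the $W$-conjugates of $P$.

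Taking $P$ to be a Borel subgroup gives the claim on the completion of $\Ab$. The claim on the completion of $\Nb$ follows from the exactness of completion. Lemma~\ref{L:hall} and Proposition~\ref{P:J} now give $\ind_P(\Jb_{L,\sigma})\subset\Jb_\sigma$. Finally, by \eqref{E:ind} the maps $\ind_P$ are transitive and $\CC[\ft]$-linear, which proves the last sentence.
\end{proof}

\no{2.3} A parameter $(s,f)$, with $s=h(v)z$, is \emph{tempered} if all the eigenvalues of $\Ad z$ have absolute value $1$. For an arbitrary parameter, let $\fu^-$, $\fl$, $\fu$ be the sums of the eigenspaces of $\Ad z$ for the eigenvalues of absolute value $<1$, $=1$, $>1$. They are stable under $\phi$. Let $P=LU$ be the corresponding parabolic subgroup. The group $L$ is the centralizer of the hyperbolic part of $z$, and $(s,f)$ is a tempered parameter of $L$.

\begin{lem}\label{L:langlands}
If a graded ideal in $\Jb_{L,\sigma}$ is full at $f$, then so is its image under $\ind_P$.
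\end{lem}

\begin{proof}
On a vector of $\fg(j)$ with $z$-eigenvalue $\zeta$, the element $s$ acts by $v^j\zeta$. Recall that $\ad f$ is injective on the positive weight spaces of a $\phi$-module, and that its image contains the negative weight spaces.

The $h$-weights of $\fe_\fp$ are negative, so $[\fp_s,f]=\fe_\fp$ and $P_sf$ is dense in $\fe_\fp$. The group $\Gb_{\sigma,f}$ is the semidirect product of the centralizer of $\sigma$ in \eqref{E:levi} and of a unipotent group. The first factor commutes with $z$, so it lies in $\Lb$. The Lie algebra of the second lies in $\fg_s$ and has negative $h$-weights, so it lies in $\fu$. Hence $\Gb_{\sigma,f}\subset P_s\times T$ and $\Hc_{\Gb_{\sigma,f}}=\Hc_{\Lb_{\sigma,f}}$.

It follows that $\pi$ has image $\overline{G_sf}$ and maps the dense orbit $G_s\times_{P_s}P_sf$ isomorphically onto $G_sf$. The complement of that orbit has smaller dimension, so its image misses $G_sf$. Thus $\ind_P(F)|_{f'}=0$ for $f'\notin\overline{G_sf}$, and
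$$\ind_P(F)|_f=\eu(\fe/[\fg_s,f])\,\eu(\fa_{\fu^-})\,\eu(\fa'_\fu)\,F|_f.$$
Since $|\alpha_i|>1$, the $h$-weights of $\fa_{\fu^-}\oplus\fa_\fl$ are positive. Since $|\alpha_i/q|<1$, those of $\fa'_\fu$ are negative. So $\ad f$ is injective on $\fa_{\fu^-}\oplus\fa_\fl$ and maps $\fa_\fu$ onto $\fa'_\fu$. This gives $\eu(\fa/\fa^f)=\eu(\fa_{\fu^-})\eu(\fa_\fl)\eu(\fa'_\fu)$, and therefore
$$\rho_f(\ind_PF)=\eu(\fe/[\fg_s,f])\,\rho_{L,f}(F).\qedhere$$
\end{proof}

\no{2.4} Consider the subgroup $\{p=1,\ x_1=\dots=x_g\}\simeq\CC^\times$ of $T$. It acts trivially on $\fe$ and with weight one on $\fa$ and $\fa'$. Denote by $F(\epsilon)\in\CC[\epsilon]$ the restriction of $F\in\Hc_{\Gb_\sigma}$ to this subgroup, and put
$$\kappa(F)=\text{the coefficient of }\epsilon^{\dim\fa}\text{ in }F(\epsilon).$$
If $F\in\Jb_\sigma$ and $\fa^f=0$, then $\kappa(F)$ is the constant term of $\rho_f(F)$. The functional $\kappa$ extends to the completion, hence to $S$. So for $F\in\Jb$ we have
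\begin{equation}\label{E:kappa}
r(F)(s,f)=0\iff\kappa(F)=0,\qquad\text{whenever }\fa^f=0.
\end{equation}

Now let $(s,f)$ be tempered. Then $\fg_s$, $\fe$, $\fa$, $\fa'$ have $h$-weights $0$, $-2$, $1$, $-1$ respectively. So $G_sf$ is open in $\fe$ and $\ad f:\fa\to\fa'$ is bijective. For $P$ as in \S2.2 the map $\pi$ is smooth over this open orbit. Its fiber $Y=\pi^{-1}(f)\subset G/P$ is smooth, projective and equidimensional, possibly empty, and
\begin{equation}\label{E:int}
\ind_P(F)(\epsilon)=\int_YF\,\eu(\fa/\fa_\fp)\,\eu(\fa'_\fu).
\end{equation}
Here the integrand lies in $H^*(Y)[\epsilon]$.

\begin{lem}\label{L:tempered}
Let $(s,f)$ be tempered.

$(a)$ A graded ideal in $\Jb_\sigma$ on which $\kappa$ is not identically zero is full at $f$.

$(b)$ Assume that $s\in L$, $f\in\fp$ and $\dim\fa_\fu=\dim\fa'_\fu$. If $\kappa_L$ is not identically zero on an ideal of $\Hc_{\Lb_\sigma}$, then $\kappa$ is not identically zero on its image under $\ind_P$.
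\end{lem}

\begin{proof}
$(a)$ The restriction $\Hc_{\Gb_\sigma}\to\Hc_{\Gb_{\sigma,f}}$ is onto, by \eqref{E:gr} for $V=0$ and because $[\fg_s,f]=\fe$. So the image of our ideal under $\rho_f$ is a graded ideal. It contains an element with nonzero constant term, so it is the whole ring. The vanishing condition in the definition of fullness is empty here.

$(b)$ The variety $Y$ is not empty. Let $d$ be its dimension, and let $\omega\in\Hc_{\Lb_\sigma}$ be the class of an ample equivariant line bundle on $G/P$. Since $\omega^d$ kills $H^{>0}(Y)$, formula \eqref{E:int} gives
$$\ind_P(\omega^dF)(\epsilon)=\epsilon^{\dim\fa-\dim\fa_\fl}\,F(\epsilon)\int_Y\omega^d.$$
Thus $\kappa(\ind_P(\omega^dF))$ is a positive multiple of $\kappa_L(F)$.
\end{proof}

\section{Exceptional parameters}

\no{3.1} Let $(s,f)$ be a parameter, with $s=h(v)z$. Let $T_0$ be a maximal torus of the centralizer of $z$ in $Z_\phi$. Its centralizer $L_0$ in $G$ is a Levi subgroup containing $z$ and the image of $\phi$. The centralizer of $(z,\phi)$ in $\fl_0$ is $\mathrm{Lie}\,T_0$, which is the center of $\fl_0$.

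We call the simple ideals $\fk$ of $\fl_0$ the \emph{factors} of the parameter. For each of them the subalgebra $\fm=\fk^z$ is semisimple, and the component $f_\fk$ of $f$ is distinguished in $\fm$. In particular $\Ad z$ has finite order on $\fl_0$, so $(s,f)$ is tempered in $L_0$. The Levi subgroup $L$ of \S2.3 contains the centralizer of $z$, and $T_0$ contains the connected center of $L$. So $L_0\subset L$, and the parameter has the same factors in $L$ as in $G$.

Replacing $z$ by an element of $zT_0$ changes neither $T_0$ nor the action of $z$ on $\fl_0$. By the conjugacy of Cartan subgroups \cite{Se}, each connected component of $\Pc$ is the image of such a coset $zT_0$, with $z$ in a compact subgroup. Hence the factors, together with $\fm$, $f_\fk$ and $\fa_\fk$, are constant up to conjugacy on each component.

We call a parameter \emph{generic} if it is tempered and if $\fg_s\subset\fl_0$ and $\fa=\fa_{\fl_0}$. In that case we also have $\fa'=\fa'_{\fl_0}$. Since $T_0$ has no fixed vector in $\fg/\fl_0$, the generic parameters are Zariski dense in $\Pc$.

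\begin{lem}\label{L:list}
Let $\fk$ be a factor. We have $\fa_\fk\neq0$ if and only if $t$ is resonant, $f_\fk$ is regular in $\fm$, and $(\fk,\fm)$ is in the following table.
$$\begin{array}{c|c|c|c}
\text{type}&\fk&\fm&M\\\hline
\mathrm{I}&E_7&A_3+A_3+A_1&\CC^4\otimes\CC^4\otimes\CC^2\\
\mathrm{II}&E_8&A_7+A_1&\Lambda^2\CC^8\otimes\CC^2\\
\mathrm{III}&E_8&D_5+A_3&\CC^{16}\otimes\CC^4
\end{array}$$
In that case $\fa_\fk=M(1)^{\oplus m}$ and $\fa'_\fk=M(-1)^{\oplus m}$. Here $m$ is the number of indices $i$ with $\alpha_i^2=-q$, and $M\subset\fk$ is an eigenspace of $z$. Up to an automorphism of $\fm$ it is the module shown in the table, where $\CC^{16}$ is a half-spin module.
\end{lem}

The proof is in the appendix. We say that a factor has type I, II or III only when $\fa_\fk\neq0$. A parameter is \emph{exceptional} if it has a factor of type I or II. The exceptional parameters form a union $\Pc^{exc}$ of connected components of $\Pc$.

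For a factor of any of the three types, $\fh_\fk=\fk\cap\fg_s=\fm(0)$ is a Cartan subalgebra of $\fk$, and $\fe_\fk=\fm(-2)$ is spanned by the negative simple root vectors of $\fm$. The $s$-stable Borel subalgebras of $\fk$ are the finitely many ones which contain $\fh_\fk$. We write $\fn$ for the nilpotent radical of a Borel subalgebra $\fb$.

\no{3.2} We begin with type III. Write $f_\fk=f'+f''$ according to the decomposition $D_5+A_3$, and let $h'$, $h''$ be the corresponding cocharacters.

\begin{lem}\label{L:III}
In type III the map $\ad f':\fa_\fk\to\fa'_\fk$ is bijective. Moreover, there is an $s$-stable Borel subalgebra $\fb\subset\fk$ containing $f_\fk$ such that $\dim\fa_\fn=\dim\fa'_\fn$.
\end{lem}

\begin{proof}
Under the principal $SL_2$ of $D_5$, the module $\CC^{16}$ is the sum of the simple modules of dimensions $11$ and $5$. So $f':\CC^{16}(j)\to\CC^{16}(j-2)$ is bijective for $j=4,2,0,-2$. We have
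$$M(\pm1)=\bigoplus_{n\in\{-3,-1,1,3\}}\CC^{16}(\pm1-n)\otimes\CC^4(n),$$
and the first claim follows. Choose $\fb\supset\fh_\fk$ containing the root spaces of negative $h''$-weight, and also those of $h''$-weight zero and negative $h'$-weight. It contains $f_\fk$. The spaces $M(\pm1)\cap\fn$ are the sums of the terms with $n<0$, so both have dimension $4$.
\end{proof}

\no{3.3} Types I and II can be treated together. Let $\xi_1,\dots,\xi_4,\eta_1,\dots,\eta_4$ be the weights of the two modules $\CC^4$ in type I, and the weights of $\CC^8$ in type II. Let $\theta_1,\theta_2$ be the weights of $\CC^2$. In each module the weights are listed in decreasing order for $h$. Put $[abc]=\xi_a+\eta_b+\theta_c$.

In both types the weights of $M(1)$ are the seven $[abc]$ with $a+b+c=6$, and the weights of $M(-1)$ are the seven $[abc]$ with $a+b+c=7$. Let $\beta_1,\dots,\beta_7$ be the simple roots $\xi_a-\xi_{a+1}$, $\eta_b-\eta_{b+1}$ and $\theta_1-\theta_2$. The corresponding negative root vectors $f_1,\dots,f_7$ act by raising one of the three indices by one. In type II there is an eighth simple root $\xi_4-\eta_1$, and its negative root vector kills $M(1)$. Since $\sum\xi_a+\sum\eta_b=0$ and $\theta_1+\theta_2=0$, each $[abc]$ is a linear combination of $\beta_1,\dots,\beta_7$, and this combination is the same in the two types.

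\begin{lem}\label{L:cycle}
Let $\fk$ have type I or II.

$(a)$ For every $s$-stable Borel subalgebra $\fb\subset\fk$ containing $f_\fk$ we have $\dim\fa_\fn<\dim\fa'_\fn$.

$(b)$ The determinant of $\sum_{j=1}^7c_jf_j:M(1)\to M(-1)$ is a constant multiple of $c_1\cdots c_7$.
\end{lem}

\begin{proof}
$(a)$ Since $\fb$ contains $\fh_\fk$ and $f_\fk$, all the $f_j$ lie in $\fn$. Arrange the fourteen weights in the cycle
\begin{gather*}
[141],\ [241],\ [231],\ [331],\ [321],\ [421],\ [411],\\
[412],\ [312],\ [322],\ [222],\ [232],\ [132],\ [142].
\end{gather*}
They belong alternately to $M(1)$ and $M(-1)$, and neighbors differ by one in a single index. Let $\Sigma$ and $\Sigma'$ be the sets of weights of $M(1)\cap\fn$ and $M(-1)\cap\fn$. Then $\Sigma'$ contains both neighbors of each element of $\Sigma$. Hence $|\Sigma'|>|\Sigma|$, unless $|\Sigma|=7$ or $\Sigma'=\emptyset$. Now $\theta_2-\theta_1$ is a root of $\fn$, and
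\begin{align*}
[141]+[231]+[321]+[411]&=-2(\theta_2-\theta_1),\\
[142]+[232]+[322]+[412]&=2(\theta_2-\theta_1).
\end{align*}
The first relation excludes $|\Sigma|=7$ and the second excludes $\Sigma'=\emptyset$.

$(b)$ The sum of the weights of $M(1)$ minus the sum of the weights of $M(-1)$ is
$$(\xi_1-\xi_4)+(\eta_1-\eta_4)+(\theta_1-\theta_2)=\beta_1+\dots+\beta_7.$$
Every monomial $\prod c_j^{n_j}$ of the determinant therefore satisfies $\sum n_j\beta_j=\sum\beta_j$. The $\beta_j$ are linearly independent, so all the $n_j$ equal $1$.
\end{proof}

\no{3.4} Part $(a)$ will show that the Hall induction misses the exceptional parameters. Part $(b)$ produces the torsion, as follows.

\begin{prop}\label{P:torsion}
If $(s,f)$ is exceptional, there is $F\in\Nb_{L_0,\sigma}$ with $\kappa_{L_0}(F)\neq0$.
\end{prop}

\begin{proof}
We may assume that $G=L_0$. Suppose first that $G$ is simply connected of type $E_7$. Then $G_s$ is a maximal torus, with Lie algebra $\fh$. Its orbits in $\fe$ are represented by the $f_K=\sum_{j\in K}f_j$ for $K\subset\{1,\dots,7\}$. Each ring $\Hc_{\Gb_{\sigma,f_K}}$ is the polynomial ring over $\CC[\ft]$ in the $\beta_j$ with $j\notin K$. By \eqref{E:gr}, the graded $\CC[\fh]$-module $\bar\Jb=\Jb_\sigma/\ft^*\Jb_\sigma$ therefore has a filtration with subquotients
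$$Q_K\simeq\CC[\fh]/(\beta_j\;;\;j\in K),\quad\text{generated in degree }d_K=7-|K|+\rk(\ad f_K|_\fa).$$
The top quotient corresponds to $|K|=7$. It is a copy of $\CC$ in degree $d=\dim\fa$, and the quotient map is $\kappa$.

We claim that $\kappa:\bar\Jb\to\CC$ splits as a map of graded $\CC[\fh]$-modules. It suffices to show that $\mathrm{Ext}^1_{\CC[\fh]}(\CC,Q_K)$, with $\CC$ placed in degree $0$, vanishes in degree $d$ whenever $|K|\leq6$. If $|K|\leq5$ then $Q_K$ has depth at least two, and the whole group vanishes. If $|K|=6$ then $Q_K$ is a polynomial ring in one variable $\beta$. The group is then $\beta^{-1}Q_K/Q_K$, which lies in degree $d_K-1=\rk(\ad f_K|_\fa)$. This degree is less than $d$ by Lemma~\ref{L:cycle}$(b)$, and the claim is proved.

We obtain $F\in\Jb_\sigma$ with $\kappa(F)=1$ and $\beta_1F\in\ft^*\Jb_\sigma$. The second property forces $F$ to vanish on $\fh\times\{0\}$. So $F\in\Nb_\sigma$.

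In general, let $\fk$ be a factor of type I or II. The polynomial just constructed lies in $\CC[\beta_1,\dots,\beta_7]\otimes\CC[\ft]$. Using the projection $\fg_s\to\fh_\fk$, regard it as a polynomial $F_\fk$ on $\fg_s\times\ft$. Let $\tilde f\in\fe$. By \S3.3, the weights of $\fa_\fk$ and $\fa'_\fk$ are the same as in the first case, and $\tilde f$ acts on $\fa_\fk$ through its projection to the span of $f_1,\dots,f_7$. The identity component of $\Gb_{\sigma,\tilde f}$ fixes this projection. So the restriction of $F_\fk$ to this identity component is divisible by $\eu(\fa_\fk/\fa_\fk^{\tilde f})$. The restriction of $F_\fk\cdot\eu(\fa/\fa_\fk)$ is then divisible by $\eu(\fa/\fa^{\tilde f})$.

Let $F$ be the average of $F_\fk\cdot\eu(\fa/\fa_\fk)$ over $\pi_0(G_s)$. It has the same divisibility properties, and the quotients are now invariant under the full groups $\Gb_{\sigma,\tilde f}$. It vanishes on $\fg_s\times\{0\}$, and $\kappa(F)=1$.
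\end{proof}

\section{The isomorphism}

\no{4.1} We keep an admissible point $t\in T$ fixed.

\begin{prop}\label{P:main}
Let $(s,f)$ be a parameter.

$(a)$ If it is not exceptional, then $\Ab_\sigma$ is full at $f$.

$(b)$ If it is exceptional, then $\Nb_\sigma$ is full at $f$.

$(c)$ If it is exceptional, then $r(F)(s,f)=0$ for all $F\in\Ab$.

$(d)$ If it is not exceptional, then $r(F)(s,f)=0$ for all $F\in\Nb$.
\end{prop}

\begin{proof}
For $(a)$ and $(b)$ we may assume that the parameter is tempered, by Lemmas~\ref{L:local} and~\ref{L:langlands} and by \S3.1. By Lemma~\ref{L:tempered}$(a)$ we must then show that $\kappa$ is not identically zero on the ideal in question. Let $P=L_0U$ be a parabolic subgroup with Levi factor $L_0$. Since $\fu$ is stable under $\phi$ and $s$, we have $\dim\fa_\fu=\dim\fa'_\fu$. So Lemma~\ref{L:tempered}$(b)$ reduces us to the case $G=L_0$. Part $(b)$ is now Proposition~\ref{P:torsion}.

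For $(a)$, choose in each factor $\fk$ an $s$-stable Borel subalgebra containing $f_\fk$. In type III we take the one of Lemma~\ref{L:III}. In the other factors $\fa_\fk=\fa'_\fk=0$, and any choice will do. We get a Borel subgroup $B$ with $s\in B$, $f\in\fb$ and $\dim\fa_\fn=\dim\fa'_\fn$. For a maximal torus we have $\fa=0$, because $\alpha_i\neq1$, and so $\kappa(1)=1$. Lemma~\ref{L:tempered}$(b)$, applied to $B$ and to the unit ideal, proves $(a)$.

For $(c)$ and $(d)$ we may assume that the parameter is generic, because $r(F)$ is a regular function on $\Pc$ and $\Pc^{exc}$ is a union of components.

$(c)$ By \eqref{E:kappa} we must show that $\kappa\circ\ind_B=0$ for each Borel subgroup $B$ containing $s$. The points of the fiber $Y$ are $s$-stable Borel subalgebras $\fb$ containing $f$. Over $Y$ the map $\ad f$ embeds the bundle with fibers $\fa_\fb=\fa_\fn$ into the bundle with fibers $\fa'_\fn$. Let $\mathcal Q$ be the quotient bundle. Then \eqref{E:int} becomes
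$$\ind_B(c)(\epsilon)=\epsilon^{\dim\fa}\int_Yc\,\eu(\mathcal Q).$$
Each $\fb\in Y$ contains a Cartan subalgebra of $\fg_s\subset\fl_0$, so it meets every factor in a Borel subalgebra. As $\fa=\fa_{\fl_0}$ and $\fa'=\fa'_{\fl_0}$, the bundle $\mathcal Q$ is a direct sum indexed by the factors. Let $\fk$ have type I or II. Then $\fb\cap\fk$ takes finitely many values, so it is locally constant on $Y$. The corresponding summand of $\mathcal Q$ is thus a trivial bundle on each component of $Y$, and it has positive rank by Lemma~\ref{L:cycle}$(a)$. Hence $\epsilon$ divides $\eu(\mathcal Q)$, and $\kappa(\ind_Bc)=0$.

$(d)$ Let $F\in\Nb$, so that $F(s,t)=0$. If there is no factor of type III then $\fa=0$. So $\ell_f(s,t)\neq0$, and $r(F)(s,f)=0$ by \eqref{E:gammar}. By density, $r(F)$ vanishes at \emph{every} parameter which has no factor of type I, II or III.

Otherwise, let $\tilde f$ be obtained from $f$ by deleting the component $f''$ in each factor of type III. The torus attached to the parameter $(s,\tilde f)$ can be chosen to contain $T_0$ and a maximal torus of each deleted $A_3$. The factors of $(s,\tilde f)$ are then the factors of $(s,f)$ which were left untouched, together with factors of rank at most $5$. None of them has type I, II or III, so $r(F)(s,\tilde f)=0$. By Lemma~\ref{L:III} we have $\fa^{\tilde f}=0$. Applying \eqref{E:kappa} first to $\tilde f$ and then to $f$ gives $r(F)(s,f)=0$.
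\end{proof}

\begin{theo}\label{T:main}
For every admissible $t$ we have
$$\Cb_t=\im(\mu_t)\oplus\ker(\gamma_t).$$
The second summand is the $R(G)$-torsion submodule of $\Cb_t$. It embeds into $\CC[\Pc^{exc}]$, and its support is the image of $\Pc^{exc}$ in $H/W$. It is nonzero if and only if $t$ is resonant and $\fg$ has a simple factor of type $E_7$ or $E_8$.
\end{theo}

\begin{proof}
By parts $(a)$ and $(b)$ of Proposition~\ref{P:main}, the ideal $\Ab_\sigma+\Nb_\sigma$ is full at every $f$. So it equals $\Jb_\sigma$ for every $s$. As $\Cb_t$ is a finitely generated $R(G)$-module, we get $\Cb_t=\im(\mu_t)+\ker(\gamma_t)$. By parts $(c)$ and $(d)$, the map $r$ kills the intersection of the two submodules. This intersection is zero by Corollary~\ref{C:inj}.

By $(d)$, the map $r$ embeds $\ker(\gamma_t)$ into $\CC[\Pc^{exc}]$. This is a torsion module, since $\dim\Pc^{exc}<\dim H$. Conversely $\gamma_t$ kills all torsion elements, since $R(G)$ is a domain. By $(b)$, for each tempered point of $\Pc^{exc}$ some element of $r(\ker\gamma_t)$ does not vanish at that point. These points are dense in $\Pc^{exc}$, which gives the support.

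If $\Pc^{exc}$ is not empty, then $t$ is resonant and a Levi subalgebra of $\fg$ has a simple factor of type $E_7$ or $E_8$. Hence $\fg$ has a simple factor of one of these types. Conversely, suppose that these two conditions hold. Take a Levi subgroup of type $E_7$, a semisimple element $z$ in it whose centralizer has type $A_3+A_3+A_1$, and a regular nilpotent element $f$ of this centralizer. Then $L_0$ is the chosen Levi subgroup, and $(h(v)z,f)$ has a factor of type I.
\end{proof}

\no{4.2} We can now prove the results of the introduction.

\begin{proof}[Proof of Theorem~\ref{T:1}]
Take $t=t_X$. By Theorem~\ref{T:main}, the map $\gamma_t$ has image $\im(\Psi_X)$, it has kernel $\Cb_X^{tors}$, and it is injective on $\im(\mu_X)$. By \eqref{E:SV} there is an isomorphism $\im(\Psi_X)\to\Ub_X$ taking $\Psi_X(F)$ to $\Eis(F)$. Let $\Theta_X$ be its composition with $\gamma_t$. Any other $R(G)$-linear map with the required property agrees with $\Theta_X$ on $\im(\mu_X)$. It also kills $\Cb_X^{tors}$, because $\Ub_X$ is torsion free. So $\Theta_X$ is unique.
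\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:3}]
The first sentence is Proposition~\ref{P:J}. Let $\Omega$ be the set of admissible $t$ for which $\Pc^{exc}$ is empty. It is either the set of all admissible points or the set of nonresonant ones. So it is nonempty and open in the classical topology. By Theorem~\ref{T:main} and Nakayama's lemma, the support of the finitely generated $S$-module $\Jb/\Ab$ has no point over $\Omega$. The image of this support in $T$ is constructible, so its Zariski closure equals its classical closure and is disjoint from $\Omega$. Hence for each $t\in\Omega$ the module $\Jb/\Ab$ is killed by an element of $R\setminus\fm_t$. Since $\Cb\simeq\Jb$ and $\Ub_R=\Ab$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:2}]
Conditions $(a)$, $(b)$, $(c)$ and $(e)$ are equivalent by Theorems~\ref{T:1} and~\ref{T:main}. They imply $(d)$ by Theorem~\ref{T:3}.

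Assume $(d)$, and take $t=t_X$. The map in $(d)$ factors through $\Ab\otimes_R\CC_t\to\Jb\otimes_R\CC_t$, so the latter is injective. As $\Jb$ is flat, we get $\mathrm{Tor}_1^R(\Jb/\Ab,\CC_t)=0$. By the local criterion of flatness, $\Jb/\Ab$ is flat over $R$ at every point $(s,t)$. But it is a torsion $R$-module by Theorem~\ref{T:3}. So it vanishes at all these points, which is $(c)$.

Finally, let $t_X$ be resonant and let $G$ be simple. In type $E_7$ there is a single conjugacy class of semisimple elements with centralizer of type $A_3+A_3+A_1$. So $\Pc^{exc}$ is one point and $\Cb_X^{tors}$ is a line. In type $E_8$ the components of type I have dimension one and those of type II are points. So the support of $\Cb_X^{tors}$ is one-dimensional.
\end{proof}

\appendix

\section{Proof of Lemma~\ref{L:list}}

\no{A.1} The parameter is tempered in $L_0$, so $\fa_\fk$ is a direct sum of subspaces of $\fk(1)$. We first determine when $\fk(1)\neq0$.

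The subalgebra $\fm$ is semisimple. By \cite[Ch.~8]{Ka} it is obtained by deleting one node from the extended Dynkin diagram of $\fk$, and the order $n$ of $\Ad z$ on $\fk$ is the mark of that node. Distinguished nilpotent elements are even \cite[Ch.~8]{CM}, so $h(-1)$ acts trivially on $\fm$. In particular $\fk(1)=0$ if $n=1$.

Let $n>1$. The eigenspace $M_1$ of $z$ which contains the deleted root is a simple $\fm$-module. Its eigenvalue is a primitive $n$th root of unity, and together with $\fm$ it generates $\fk$. So $h(-1)$ acts on $M_1$ by a sign, and $\fk(1)\neq0$ if and only if this sign is $-1$. The linear relation between the roots of the extended diagram shows that the $n$th power of the sign is $1$. It remains to examine the even marks.

\no{A.2} We use the classification of distinguished orbits in \cite[Ch.~8]{CM}. In type $A$ they are regular. In orthogonal types their Jordan blocks have distinct odd sizes, and in symplectic types they have distinct even sizes. If $\fk$ is classical, then $M_1$ is the tensor product of the natural modules of two orthogonal algebras or of two symplectic algebras. The sign is then $+1$.

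For an orthogonal partition $(\lambda_i)$ with odd parts, $h(-1)$ acts on the spin and half-spin modules by $(-1)^{\sum(\lambda_i^2-1)/8}$. For the distinguished orbits that we need, this gives
$$\begin{array}{c|l|l}
&\text{sign }+1&\text{sign }-1\\\hline
B_4&(9),\ (5,3,1)&\\
D_5&(9,1)&(7,3)\\
D_6&&(11,1),\ (9,3),\ (7,5)\\
D_8&(15,1),\ (13,3),\ (11,5),\ (9,7),\ (7,5,3,1)&
\end{array}$$
On the module of dimension $56$ of $E_7$ the sign is $(-1)^\nu$, where $\nu$ counts the labels $2$ at the nodes $2,5,7$ of the weighted diagram, in Bourbaki's numbering. We have $\nu=3$ for the orbits $E_7$, $E_7(a_1)$, $E_7(a_2)$ and $\nu=1$ for $E_7(a_3)$, $E_7(a_4)$, $E_7(a_5)$. So this sign is always $-1$.

Here are all the cases with an even mark in the exceptional types. Modules are denoted by their dimensions.
$$\begin{array}{c|l|l|l}
\fk&\fm&M_1&\text{sign}\\\hline
G_2&A_1+A_1&4\otimes2&+\\
F_4&C_3+A_1&14\otimes2\subset\Lambda^36\otimes2&+\\
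F_4&A_3+A_1&4\otimes2&+\\
F_4&B_4&16&+\\
E_6&A_5+A_1&\Lambda^36\otimes2&+\\
E_7&D_6+A_1&32\otimes2&+\\
E_7&A_7&\Lambda^48&+\\
E_7&A_3+A_3+A_1&4\otimes4\otimes2&-\\
E_8&D_8&128&+\\
E_8&E_7+A_1&56\otimes2&+\\
E_8&A_5+A_2+A_1&6\otimes3\otimes2&+\\
E_8&A_7+A_1&\Lambda^28\otimes2&-\\
E_8&D_5+A_3&16\otimes4&-\text{ for }(9,1),\ +\text{ for }(7,3)
\end{array}$$

\no{A.3} The three cases with sign $-1$ are those of the lemma. In each of them $f_\fk$ is regular in $\fm$, we have $n=4$, and $h(-1)$ acts on $\fk$ as $z^2$. So the odd $h$-weights occur exactly in the eigenspaces of $z$ for the eigenvalues $\pm\sqrt{-1}$. These eigenspaces are $M_1$ and its dual, and the dual is the twist of $M_1$ by an automorphism of $\fm$. The eigenvalues of $s$ on $\fk(1)$ are therefore the two numbers $\pm\sqrt{-1}\,v$. Thus $\fk\cap\fg[\alpha_i]\neq0$ if and only if $\alpha_i^2=-q$. By the normalization of \S1.5 all such $\alpha_i$ are equal. The lemma follows, with $M$ the eigenspace of $z$ for the eigenvalue $\alpha_i/v$. \qed

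\end{document}
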